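# Exactness of gluing, Eisenstein series and Hecke operators on $\mathrm{Bun}_G$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the finite $\overline{\mathbb Q}_\ell$-sheaves on $\mathrm{Bun}_n$ form the bounded derived category of an abelian category of finite length. Up to prescribed shifts, extension from Harder–Narasimhan strata, geometric Eisenstein series, Bernstein–Zelevinsky duality and all Hecke operators are exact for it. The shift for a Hecke operator is half of the Frobenius weight, and no condition is imposed on the $L$-parameter. For any split reductive group, the same holds on a subcategory which contains all principal series and is expected to be everything. We deduce sharp vanishing theorems for the gluing functors between arbitrary strata and for the cohomology of local shtuka spaces.

## 1. Introduction

### 1.1. Motivation and overview

The category of sheaves on $\mathrm{Bun}_G$ is glued from the categories of smooth representations of the groups $G_b(E)$ [FS21]. Miles [Mil25] expresses the gluing functors $i_{b_2}^*Ri_{b_1,*}$ through the cohomology of strata in the charts $\mathcal M_b$, and computes them for the first specializations in $\mathrm{Bun}_2$.

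His computations show that the usual t-structures fit these functors badly. The trivial representation produces a class in degree $3$ along a stratum of codimension $2$, so $Ri_{b_1,*}$ is not perverse t-exact. Similarly, the Lubin–Tate and Drinfeld towers show that Hecke operators are exact for neither the perverse t-structure nor Hansen's hadal t-structure [Han23]. The known exactness and splitting theorems therefore localize at supercuspidal or generic parameters [Han21, Ham22, HL23, YZ25, GHILZ26].

We show that these failures can be removed at all parameters at once. One shifts each representation by an amount depending on its supercuspidal support, and one counts the twist $(1)[1]$ as having degree zero.

### 1.2. Main results for split reductive groups

Let $G$ be split over a finite extension $E/\mathbb Q_p$ with residue field $\mathbb F_q$, and let $\Lambda=\overline{\mathbb Q}_\ell$. Fix a homomorphism $v:\Lambda^\times\to\mathbb R$ with $v(q)=1$. The *slope* of an irreducible representation of $W_E$ is $v$ of any eigenvalue of a geometric Frobenius element. For $v=\log_q|\iota(\cdot)|$ with $\iota:\Lambda\cong\mathbb C$, it is half of the weight.

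Let $\mathcal D_G$ be the category of *finite* sheaves on $\mathrm{Bun}_G$: those whose stalks, taken together, have total cohomology of finite length. On $\mathcal D_G$ each Hecke operator splits by slopes as $T_V=\bigoplus_sT_V^s$.

A *pair* $x=(b,\pi)$ consists of $b\in B(G)$ and an irreducible smooth representation $\pi$ of $G_b(E)$. Put
$$\Delta_x=i^{\mathrm{ren}}_{b\sharp}\pi,\qquad \nabla_x=i^{\mathrm{ren}}_{b!}\pi,$$
and let $d(x)$ be the dimension of the Bernstein component of $\pi$. We say that $x$ *occurs in $A$ in degree $k$* if $\pi$ is a subquotient of $H^k(i_b^{*\mathrm{ren}}A)$.

A pair is *accessible* if it occurs in some $\mathrm{Eis}_P\nabla_y$, where $y$ is a pair for the Levi factor of $P$ with supercuspidal $L$-parameter. We allow $P=G$. Let $\mathcal D_G^{\mathrm{acc}}$ consist of the finite sheaves in which only accessible pairs occur.

**Theorem 1.1** (§5.1). *There are a real-valued function $\eta$ on accessible pairs, depending only on the cuspidal support, and abelian subcategories $\mathcal H^a_G\subset\mathcal D_G$ of finite length for $a\in\mathbb R$, with $\mathcal H_G^{a+1}=\mathcal H_G^a[-1]$, such that the following hold for $G$ and its Levi subgroups.*

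1. *$\mathcal D_G^{\mathrm{acc}}\simeq\bigoplus_{0\le a<1}D^b(\mathcal H_G^a)$.*
2. *Both $\Delta_x$ and $\nabla_x$ lie in $\mathcal H_G^{-\eta(x)}$. Up to shift, the simple objects are the images $\mathcal L_x$ of the maps $\Delta_x\to\nabla_x$.*
3. *For every parabolic $P$ with Levi factor $M$, and all $V$, $s$ and $a$,*
$$\mathrm{Eis}_P(\mathcal H_M^a)\subset\mathcal H_G^a,\qquad T_V^s(\mathcal H_G^a)\subset\mathcal H_G^{a+s},\qquad \mathbb D_{\mathrm{BZ}}(\mathcal H_G^a)=\mathcal H_G^{-a}.$$
4. *Every simple object embeds in a shift of some $\mathrm{Eis}_P\nabla_y$, where $y$ has supercuspidal parameter.*

Call a pair *principal* if its supercuspidal support is a character factoring through the algebraic cocentre of a Levi subgroup. This includes all representations with Iwahori-fixed vectors. Define the exponent $e(\pi)$ by $\langle e(\pi),\lambda\rangle=-v(\omega_\pi(\lambda(\varpi)))$, for central cocharacters $\lambda$ of $G_b$.

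**Proposition 1.2** (§5.2). *Principal pairs are accessible, and for them*
$$\eta(b,\pi)=\langle e(\pi),\nu_b\rangle+\tfrac12\operatorname{rk}_EG_b .$$

The applications hold for arbitrary strata.

**Theorem 1.3** (§5.3). *Let $x_1=(b_1,\pi_1)$ be accessible, and let $x_2=(b_2,\pi_2)$ be any pair.*

1. *If $x_2$ occurs in $i^{\mathrm{ren}}_{b_1*}\pi_1$ in degree $k$, then $x_2$ is accessible and*
$$k\in\bigl(\eta(x_2)-d(x_2)\bigr)-\bigl(\eta(x_1)-d(x_1)\bigr)-\mathbb N .$$
2. *If $\pi_2\boxtimes\sigma$ is an irreducible subquotient of $H^k(i_{b_2}^{*\mathrm{ren}}T_V\nabla_{x_1})$ and $\sigma$ has slope $s$, then $x_2$ is accessible and*
$$k-s\in\eta(x_2)-\eta(x_1)+\mathbb N .$$

The complexes in (2) are the isotypic parts of the compactly supported intersection cohomology of local shtuka spaces [FS21, IX.3]. The bound is independent of $V$. For the unnormalized functors studied in [Mil25], part (1) takes the following form.

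**Corollary 1.4.** *Put $h(b,\pi)=\langle\rho,\nu_b\rangle+\langle e(\pi),\nu_b\rangle-\frac12\operatorname{rk}_EG_b$. If both pairs are principal and $\pi_2$ is a subquotient of $H^k(i_{b_2}^*Ri_{b_1,*}\pi_1)$, then $h(b_2,\pi_2)-h(b_1,\pi_1)-k$ is a non-negative integer.*

### 1.3. Main results when $G=\mathrm{GL}_n$

**Proposition 1.5** (§5.2). *For $G=\mathrm{GL}_n$ every pair is accessible.*

So Theorems 1.1 and 1.3 apply to all finite sheaves on $\mathrm{Bun}_n$. The bounds are attained by Miles' examples and by Drinfeld's upper half space (§5.4).

For general $G$ we do not prove that every pair is accessible. This follows from the expected description of cuspidal sheaves (Remark 5.1). Outside the principal pairs, we determine $\eta$ by an inductive rule and not by a closed formula. Our method does not apply to torsion coefficients.

### 1.4. Methods and earlier work

Our t-structure is a shifted form of the hadal one, and Lemma 2.4 adapts Hansen's construction. The shift was suggested by the Koszul-perverse t-structure of Cautis and Williams [CW23].

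The proof is an induction on Levi subgroups, and it does not use the categorical conjecture. The key step is the vanishing of negative extensions between Eisenstein series. We use a Hecke operator to move one of the two series far from the semistable locus. We then straighten the other, much as Bezrukavnikov does on the nilpotent cone [Bez03]. What remains is a gluing functor between two very unstable strata. It is computed by an open Zastava space [BFGM02], and the geometric Gindikin–Karpelevich decomposition (cf. [Kam10, McN11]) shows that its kernel involves only the twists $(j)[j]$.

### 1.5. Outline of the sections

§2: we recall the formalism and fix normalizations.

§3: we bound the gluing functors far from the semistable locus.

§4: we construct $\eta$.

§5: we deduce the results above and compare them with known computations.

### 1.6. Notation and conventions

- We fix $\ell\ne p$, $\sqrt q\in\Lambda$ and a uniformizer $\varpi$. The set $\mathbb N$ contains $0$.
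- $T\subset B$ is a Borel pair with Weyl group $W$, and $|\cdot|$ is a $W$-invariant Euclidean norm on $X_*(T)_{\mathbb R}$. Levi and parabolic subgroups contain $T$. For $P=MU$, the opposite parabolic is $\bar P$ and the sum of the roots of $U$ is $2\rho_P$.
- $\nu_b$ is the dominant Harder–Narasimhan point of $\mathcal E_b$, where $\mathcal O(1)$ has slope $1$. The degree of an $M$-bundle lies in $\pi_1(M)$. Basic points are minimal for the order on $B(G)$, which describes the topology of $\mathrm{Bun}_G$ [Vie24].
- $\delta_b=|2\rho_P|$, where $P$ is the Harder–Narasimhan parabolic of $\mathcal E_b$. This is the $\delta_T$ of [Mil25] and the inverse of the $\delta_b$ of [Han23]. Thus $i_{b?}^{\mathrm{ren}}N=i_{b?}(N\otimes\delta_b^{1/2})[-\langle2\rho,\nu_b\rangle]$. We write $A_b=i_b^{*\mathrm{ren}}A$.
- On $\mathrm{Div}^1$, $\Lambda(1)$ is the cyclotomic character, of slope $-1$. We put $\{n\}=[n](n/2)$.
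- ${}^\perp\mathcal C$ is the class of finite $A$ with $\operatorname{Hom}(A,C)=0$ for all $C\in\mathcal C$, and $\mathcal C^\perp$ is defined similarly. No shifts are implied. An *extension* of objects means a finite iterated extension.

## 2. Sheaves on $\mathrm{Bun}_G$

We use the six-functor formalism obtained from the motivic sheaves of [Sch25] by base change along the $\ell$-adic realization over $\overline{\mathbb F}_q$. On $\mathrm{Bun}_G$ it recovers $D_{\mathrm{lis}}(\mathrm{Bun}_G,\Lambda)$. As in [HM26], the results of [HHS24] and [HI24] are used with these coefficients.

### 2.1. Strata and Eisenstein series

Write $\mathbb D=\mathbb D_{\mathrm{BZ}}$. Consider $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$ and the invertible sheaf
$$\kappa_P=|2\rho_P|^{1/2}[-\langle2\rho_P,\deg\rangle]$$
on $\mathrm{Bun}_M$. Its square pulls back to the dualizing complex of $\mathrm{Bun}_P$ [HI24]. Put $\mathrm{Eis}_PA=\mathfrak p_!\mathfrak q^*(A\otimes\kappa_P)$ and $\mathrm{CT}_PA=\kappa_P\otimes\mathfrak q_!\mathfrak p^*A$. We use the following results; see [Han23, §1.1] and [HHS24, §1 and Corollary 2.2.5].

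**(F1)** The functor $i^{\mathrm{ren}}_{b\sharp}$ is left adjoint to $A\mapsto A_b$, and both preserve compact objects. For $x=(b,\pi)$, the sheaf $\Delta_x$ is finite, is supported on $\{b'\le b\}$, and has stalk $\pi$ at $b$. The involution $\mathbb D$ satisfies $\mathbb D\nabla_x=\Delta_{x^*}[-d(x)]$. Here $x^*=(b,\pi^*)$, and $\pi^*$ is irreducible with the supercuspidal support of $\pi^\vee$. The gluing functors preserve complexes with total cohomology of finite length.

**(F2)** Eisenstein series are transitive, preserve finite sheaves, and satisfy $\mathbb D\,\mathrm{Eis}_P=\mathrm{Eis}_{\bar P}\,\mathbb D$.

**(F3)** Let $b\in B(M)$. If $\langle\alpha,\nu_b\rangle>0$ for all roots $\alpha$ of $U$, then $M_b=G_b$ and
$$\mathrm{Eis}_P\,i^{\mathrm{ren}}_{b!}=i^{\mathrm{ren}}_{b!},\qquad \mathrm{Eis}_{\bar P}\,i^{\mathrm{ren}}_{b\sharp}=i^{\mathrm{ren}}_{b\sharp},\qquad(\mathrm{CT}_PA)_b=A_b .$$
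If $\nu_b$ is central in $G$, then $\mathrm{Eis}_P\,i_{b!}=i_{b!}\operatorname{Ind}$, with normalized parabolic induction.

Call a pair *elementary* if $b$ is basic and $\pi$ is supercuspidal. A Levi subgroup of $G_b$ determines a semistable reduction of $\mathcal E_b$ to a Levi subgroup $M$ of $G$. So the supercuspidal support of $\pi$ gives an elementary pair $y$ for $M$. We call $(M,y)$ the *cuspidal support* of $x=(b,\pi)$. It is well defined up to $W$, and $M\ne G$ unless $x$ is elementary.

Jacquet's theorem and (F3) give the following.

**(F4)** The representation $\pi$ embeds in a representation $I$ with $i^{\mathrm{ren}}_{b!}I=\mathrm{Eis}_P\nabla_y$, and is a quotient of a representation $I'$ with $i^{\mathrm{ren}}_{b\sharp}I'=\mathrm{Eis}_{P'}\nabla_y$. Here $P$ and $P'$ have Levi factor $M$, and all constituents of $I$ and $I'$ have the supercuspidal support of $\pi$.

### 2.2. Hecke operators

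The operator $T_V$ integrates $A(\mathcal E')\otimes\mathcal S_V$ over the modifications $\mathcal E'\dashrightarrow\mathcal E$ at a point $D\in\mathrm{Div}^1$. We label the Satake sheaves $\mathcal S_V$ so that, for a torus, $T_\lambda$ raises degrees by $\lambda$.

Hecke operators preserve finite sheaves [FS21, IX.2.2], whose endomorphism algebras are finite-dimensional. The generalized eigenspaces of a fixed geometric Frobenius element, grouped according to $v$, therefore define triangulated functors $T^s_V$.

**(F5)** We have $T^s_{V\otimes V'}=\bigoplus_tT_V^tT_{V'}^{s-t}$. The functor $T^{-s}_{V^\vee}$ is left and right adjoint to $T^s_V$, and $\mathbb DT_V^s=T^{-s}_{V'}\mathbb D$ for $V'=\mathrm{sw}^*V^\vee$. These follow from [FS21, IX.2], since the identities there hold over $\mathrm{Div}^1$.

**(F6)** The category $\mathcal D_G$ is a direct sum indexed by semisimple parameters, and Hecke operators preserve the summands. Both $\Delta_x$ and $\nabla_x$ lie in the summand of one parameter $\varphi_x$, and $\varphi_{x^*}$ is its Chevalley twist. If $\varphi_x$ is supercuspidal, meaning that it factors through no proper parabolic, then $x$ is elementary [FS21, IX.5, IX.7].

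Two normalizations are important. First, write $V|_{\widehat M}=\bigoplus_{\theta\in\pi_1(M)}V_\theta$. A $P$-reduction of $\mathcal E$ induces one of $\mathcal E'$. On the locus $\deg\mathcal E_M-\deg\mathcal E'_M=\theta$, the $!$-pushforward of $\mathcal S_V$ to the modifications of $\mathcal E_M$ is
$$\mathcal S_{V_\theta}\{-\langle2\rho_P,\theta\rangle\}.\tag{2.1}$$
This is the compatibility of geometric Satake with constant terms [FS21, VI].

Second, let $\underline\chi$ be the local system on $\mathrm{Bun}_{\mathbb G_m}$ given by a character $\chi$ of $E^\times$. By class field theory, $\underline\chi(\mathcal L(D))$ is $\underline\chi(\mathcal L)$ twisted by a character of $W_E$ of slope $-v(\chi(\varpi))$. For $\chi=|\cdot|^{1/2}$ the twist is $(-1/2)$. The sign can be read from $R\Gamma_c(\mathcal{BC}(\mathcal L))=|\cdot|[-2\deg\mathcal L]$, valid in positive degree, and $\mathcal{BC}(\mathcal L(D))/\mathcal{BC}(\mathcal L)=\mathbb A^1$. On the locus above we obtain
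$$\kappa_P(\mathcal E_M)=\kappa_P(\mathcal E'_M)\{-\langle2\rho_P,\theta\rangle\}.\tag{2.2}$$

The next lemma is standard (cf. [BG02, Ham22]). We include the proof because the order of the filtration matters.

**Lemma 2.1.** *The sheaf $T^s_V\mathrm{Eis}_PA$ has a finite filtration with graded pieces $\mathrm{Eis}_PT^s_{V_\theta}A$. The integer $\langle2\rho_P,\theta\rangle$ increases from subobjects to quotients.*

*Proof.* By base change, $T_V\mathrm{Eis}_PA$ is the pushforward of $(A\otimes\kappa_P)(\mathcal E'_M)\otimes\mathcal S_V$ from the stack of data $(\mathcal E'_P,\ \mathcal E'\dashrightarrow\mathcal E)$. Semi-infinite orbits stratify this stack by $\theta$, and the loci $\langle2\rho_P,\theta\rangle\le n$ are open [FS21, VI.3].

On a stratum, first push forward to the stack of data $(\mathcal E_P,\ \mathcal E'_M\dashrightarrow\mathcal E_M)$. By (2.1) and (2.2), the result is $A(\mathcal E_M')\otimes\mathcal S_{V_\theta}\otimes\kappa_P(\mathcal E_M)$. Its pushforward is $\mathrm{Eis}_PT_{V_\theta}A$. The excision filtration is defined over $\mathrm{Div}^1$, so it respects slopes. ∎

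Let $\|A\|$ be the maximum of $|\nu_b|$ on the support of $A$.

**Lemma 2.2.** *We have $\|\mathrm{Eis}_PA\|\le\|A\|$ and $\|T_VA\|\le\|A\|+\max|\mu|$, where $\mu$ runs over the weights of $V$.*

*Proof.* If $R$ is a representation of highest weight $\chi$, the largest slope of $R(\mathcal E_b)$ is $\langle\chi,\nu_b\rangle$. It is at most the largest slope of the graded bundle attached to a $P$-reduction. A modification of type at most $\mu$ raises it by at most $\langle\chi,\mu\rangle$. This gives inequalities in the dominance order, for which the norm is monotone on dominant elements. ∎

### 2.3. Perversities

**Definition 2.3.** A *perversity* is a partially defined, $W$-invariant real function $\eta$ on cuspidal supports $(M,y)$. We evaluate it on pairs for any Levi subgroup through their cuspidal supports. For $a\in\mathbb R$ and $k\in\mathbb Z$, we call $(x,k)$ *$a$-allowed* if $\eta(x)$ is defined and
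$$k-\eta(x)\in a+\mathbb N .$$
Let $\mathcal D_G^{\ge a}$ consist of the finite sheaves in which every occurrence is $a$-allowed.

Thus $\mathcal D_G^{\ge a}$ consists of the extensions of the $\nabla_x[-k]$ with $(x,k)$ allowed. Note that the definition includes a congruence modulo $\mathbb Z$.

**Lemma 2.4.** *Let $\mathcal N$ be the class of extensions of the $\Delta_x[-k]$ with $(x,k)$ not $a$-allowed. Then $\mathcal D_G^{\ge a}=\mathcal N^\perp$. Every finite $A$ lies in a triangle $A'\to A\to A''$ with $A'\in\mathcal N$ and $A''\in\mathcal D_G^{\ge a}$. Hence ${}^\perp\mathcal D_G^{\ge a}$ consists of the summands of objects of $\mathcal N$.*

*Proof.* The complex $A_b$ splits according to supercuspidal support, and $\operatorname{Hom}(\Delta_x[-k],A)=\operatorname{Hom}(\pi[-k],A_b)$. This group vanishes if the relevant summand lies in degrees $>k$. It is nonzero if $k$ is the lowest degree of that summand and $\pi$ is a subrepresentation of its $H^k$. This proves the first claim.

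For the second, induct on a finite open set $\Omega\subset B(G)$ containing the support. Let $b$ be closed in $\Omega$. Truncating each summand gives a triangle $N'\to A_b\to N''$, where the occurrences in $N''$ are allowed and those in $N'$ are not. Then $A$ is an extension of $i^{\mathrm{ren}}_{b\sharp}N'$, a sheaf supported on $\Omega\setminus\{b\}$, and $i^{\mathrm{ren}}_{b!}N''$, in this order. Apply the induction hypothesis to the middle term. ∎

## 3. Gluing far from the semistable locus

In this section $P=MU$ is a proper standard parabolic.

### 3.1. The local kernel

We work over $\mathrm{Div}^1$. Let $\xi$ be a local generator of the ideal of the divisor in $B^+_{\mathrm{dR}}$. The point $t^\mu=\mu(\xi)^{-1}$ of $\mathrm{Gr}_G$ raises degrees by $\mu$. For a Borel subgroup $B'\supset T$ with unipotent radical $N'$, put $S^\mu_{B'}=LN'\cdot t^\mu$.

For $\theta\in\pi_1(M)$, let $Y^\theta=\mathrm{Gr}_U\times_{\mathrm{Gr}_G}\mathrm{Gr}^\theta_{\bar P}$. It has an $L^+M$-equivariant map $f$ to $\mathrm{Gr}^\theta_M$. Define a sheaf on the local Hecke stack of $M$ by
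$$\mathcal K^\theta=f_!\Lambda\{\langle2\rho_P,\theta\rangle\}.$$

**Lemma 3.1.** *The space $\mathrm{Gr}_U\cap S^\mu_{\bar B}$ is bounded, and it is empty unless $\mu$ is a sum of coroots of $U$. Its relative cohomology $R\Gamma_c(\mathrm{Gr}_U\cap S^\mu_{\bar B})\{\langle2\rho,\mu\rangle\}$ is an extension of sheaves $\Lambda(j)[j]$.*

*Proof.* Choose a minimal gallery of Borel subgroups from $B_0=(\bar B\cap M)U$ to $B_n=\bar B$, with unipotent radicals $N_i$. Let $\beta_i$ be the root of $B_{i-1}$ that is not a root of $B_i$. The $\beta_i$ are exactly the roots of $U$. Write $u\in LU$ as $u_{\beta_n}(a_n)\cdots u_{\beta_1}(a_1)$, and define $\mu_i$ by
$$y_i:=u_{\beta_i}(a_i)\cdots u_{\beta_1}(a_1)\cdot t^0\in S^{\mu_i}_{B_i}.$$
The $\beta_j$ with $j>i$ are roots of $B_i$, so also $u\cdot t^0\in S^{\mu_i}_{B_i}$. Hence the sequences $(\mu_i)$ index a stratification of $\mathrm{Gr}_U$.

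The projection $N_{i-1}\to U_{\beta_i}$ sends $y_{i-1}$ to a class $c_i\in B_{\mathrm{dR}}/\xi^{-\langle\beta_i,\mu_{i-1}\rangle}B^+_{\mathrm{dR}}$, and
$$y_i\in L(N_{i-1}\cap N_i)\,u_{\beta_i}(a_i+c_i)\,t^{\mu_{i-1}}.$$
The Iwasawa decomposition in $\mathrm{SL}_2$ gives $\mu_i=\mu_{i-1}+m_i\beta_i^\vee$, where $m_i\ge0$ is the pole order of $\xi^{\langle\beta_i,\mu_{i-1}\rangle}(a_i+c_i)$. So only finitely many strata have $\mu_n=\mu$. On each of them the poles of the $a_i$ are bounded, by induction on $i$.

Fix such a stratum $Y$. Its preimage in $LU$ lies in a conjugate $\Gamma$ of $L^+U$ by some $t^\lambda$. Let $K\subset L^+U$ be a sufficiently deep principal congruence subgroup of $\Gamma$. The coordinates identify $\Gamma/K$ with a product $\prod_i\xi^{-r_i}B^+_{\mathrm{dR}}/\xi^{l_i}B^+_{\mathrm{dR}}$. The preimage $\widetilde Y\subset\Gamma/K$ of $Y$ is an iterated affine bundle over $Y$ of dimension $\sum l_i$.

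We can also build $\widetilde Y$ one coordinate at a time. The $i$-th step is an iterated affine bundle of dimension $l_i+m_i+\langle\beta_i,\mu_{i-1}\rangle$, from which a subbundle of codimension one is removed when $m_i>0$. For a step $g$ of dimension $e$, the sheaf $g_!\Lambda\{2e\}$ is $\Lambda$, or an extension of $\Lambda(1)[1]$ and $\Lambda$. Therefore $R\Gamma_c(Y)\{2e_Y\}$ is an extension of sheaves $\Lambda(j)[j]$, where
$$e_Y=\sum_i\bigl(m_i+\langle\beta_i,\mu_{i-1}\rangle\bigr)=\sum_jm_j\Bigl(1+\sum_{i>j}\langle\beta_i,\beta_j^\vee\rangle\Bigr).$$
Now $\sum_{i>j}\beta_i=\rho_{B_j}+\rho$. Also $\langle\rho_{B_j},\beta_j^\vee\rangle=-1$, because $-\beta_j$ is simple for $B_j$. So $e_Y=\langle\rho,\mu\rangle$ for every stratum, and excision finishes the proof. ∎

**Corollary 3.2.** *The sheaf $\mathcal K^\theta$ is an extension of sheaves $\mathcal S_V(j)[j]$, with $V\in\operatorname{Rep}\widehat M$ and $j\in\mathbb N$.*

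*Proof.* It has bounded support by Lemma 3.1. Consider the weight functors $F_\mu=R\Gamma_c(S^\mu_{\bar B\cap M},-)\{\langle2\rho_M,\mu\rangle\}$. By base change, $F_\mu\mathcal K^\theta$ is the complex of Lemma 3.1 for each $\mu$ lifting $\theta$.

On a Schubert cell that is open in the support, an extremal weight functor computes the stalk up to shift and twist. Stabilizers are connected, so induction on the support shows that $\mathcal K^\theta$ is stratified mixed Tate.

On such complexes $F=\bigoplus F_\mu$ is perverse t-exact and conservative. The simple perverse objects are the Tate twists of the $\mathcal S_V$ with $V$ irreducible, and $F(\mathcal S_V(j))=V(j)$; see [FS21, VI.7] and its motivic form in [Sch25]. Hence every constituent of ${}^pH^{-j}(\mathcal K^\theta)$ has the form $\mathcal S_V(j)$. ∎

### 3.2. The open Zastava space

**Proposition 3.3.** *Let $\eta$ be a perversity such that $T^s_V\mathcal D_M^{\ge a}\subset\mathcal D_M^{\ge a+s}$ for all $V,s,a$. Let $b',b''\in B(M)$, with $b''$ basic, and put $m=\langle2\rho_P,\nu_{b''}-\nu_{b'}\rangle$. Assume that*
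$$\langle\alpha,\nu_{b'}\rangle>0,\qquad\langle\alpha,\nu_{b''}\rangle>\max(m,0)$$
*for all roots $\alpha$ of $U$. If $A\in\mathcal D_M^{\ge a}$ is supported at $b''$, then every occurrence in $\mathrm{Eis}_{\bar P}A$ on the stratum $b'$ is $a$-allowed.*

*Proof.* Let $Z$ be the restriction of $\mathrm{CT}_P\mathrm{Eis}_{\bar P}A$ to the component of $b'$. By (F3), it suffices to show that $Z\in\mathcal D_M^{\ge a}$.

The sheaf $Z$ is pushed forward from the stack of $G$-bundles $\mathcal E$ with reductions to $P$ and $\bar P$. Write $\mathcal E_M$ and $\mathcal E'_M$ for the respective $M$-bundles. The integrand is $A(\mathcal E'_M)\otimes\kappa_P(\mathcal E'_M)^{-1}\otimes\kappa_P(\mathcal E_M)$.

*Step 1: the reductions are generically transverse on the support.* At a geometric point with $\mathcal E_M'\cong\mathcal E_{b''}$, consider the map $\phi:\mathfrak u_{\mathcal E}\to\mathfrak g_{\mathcal E}/\bar{\mathfrak p}_{\mathcal E}$ between bundles of equal rank. Its determinant is invertible exactly where the reductions are transverse. Put $c=\min_\alpha\langle\alpha,\nu_{b''}\rangle$. The slopes of the target are at least $c$, and those of $\bar{\mathfrak p}_{\mathcal E}$ are at most $0$.

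Suppose that $\ker\phi\neq0$. This kernel lies in $\bar{\mathfrak p}_{\mathcal E}$, so it has degree at most $0$. The cokernel has positive rank, so it has degree at least $c$. Then $m=\deg\operatorname{coker}\phi-\deg\ker\phi\ge c$, a contradiction.

*Step 2: reduction to Hecke operators.* On the generically transverse locus, $\det\phi$ defines a point of $\mathrm{Div}^m=(\mathrm{Div}^1)^m/\Sigma_m$. Stratify by the number $r$ of distinct points in this divisor. Over a stratum, the orderings $(D_1,\dots,D_r)$ form a $\Sigma_r$-torsor. As $\Lambda$ has characteristic zero, the contribution of the stratum is a summand of the contribution of the torsor.

Away from the $D_i$, both reductions are induced from $\mathcal E_M$. By Beauville–Laszlo gluing, they amount to a point of the $\mathcal E_M$-twist of some $Y^{\theta_i}$ at each $D_i$. Only finitely many tuples $(\theta_i)$ appear. By (2.2) and the Künneth formula, a tuple contributes the compactly supported cohomology, over the locus of distinct points in $(\mathrm{Div}^1)^r$, of the Hecke transform of $A$ with kernel $\boxtimes_i\mathcal K^{\theta_i}$.

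By Corollary 3.2 we may replace this kernel by $\boxtimes_i\mathcal S_{V_i}(j_i)[j_i]$. The Hecke transform then extends over all of $(\mathrm{Div}^1)^r$. The extension by zero of $\Lambda$ from the locus of distinct points is
$$\bigotimes_{i<i'}\operatorname{fib}(\Lambda\to\Lambda_{D_i=D_{i'}}).$$
This is an extension of constant sheaves on partial diagonals, placed in non-negative degrees. By fusion, the contribution of a partial diagonal is a composite of functors
$$\Phi(A)=R\Gamma(\mathrm{Div}^1,T_VA(j))[j].$$

*Step 3: $\Phi$ preserves $\mathcal D_M^{\ge a}$.* By hypothesis, the part of slope $s$ of $T_VA(j)[j]$ lies in $\mathcal D_M^{\ge a+s}$. On stalks, $R\Gamma(\mathrm{Div}^1,-)$ is continuous $W_E$-cohomology. For irreducible $\sigma$, the group $H^i(W_E,\sigma)$ vanishes unless $\sigma=\Lambda$ and $i\in\{0,1\}$, or $\sigma=\Lambda(1)$ and $i\in\{1,2\}$. In each case $i+\operatorname{slope}(\sigma)\in\{0,1\}$. The hypercohomology spectral sequence gives the claim. ∎

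## 4. Construction of the perversity

**Theorem 4.1.** *There is a perversity $\eta$, defined on all pairs with supercuspidal parameter and given on $T$ by $\eta(b,\chi)=\langle e(\chi),\nu_b\rangle+\frac12\dim T$, such that for every Levi subgroup $M$:*

- *(a) if $\eta(x)$ is defined, then so is $\eta(x^*)$, and $\eta(x)+\eta(x^*)=d(x)$;*
- *(b) Eisenstein series from any Levi subgroup $M'\subset M$ send $\mathcal D^{\ge a}_{M'}$ into $\mathcal D_M^{\ge a}$;*
- *(c) $T^s_V\mathcal D_M^{\ge a}\subset\mathcal D_M^{\ge a+s}$.*

For $T$, the operator $T_\lambda$ translates $(b,\chi)$ by $\lambda$ and has slope $-\langle e(\chi),\lambda\rangle$, by §2.2. So the theorem holds there.

We treat the other Levi subgroups in order of increasing semisimple rank. Until the end of this section, $G$ denotes the one under consideration. Thus (a)–(c) hold for its proper Levi subgroups, and it remains to define $\eta$ on elementary pairs for $G$.

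### 4.1. Straightening

**Lemma 4.2.** *Let $Q$ be a proper parabolic with Levi factor $M$, and let $A\in\mathcal D_M^{\ge a}$. Then $\mathrm{Eis}_QA$ is an extension of objects of the following two types, with $(x,k)$ $a$-allowed:*

- *(I) $\nabla_x[-k]$, where $x$ is not elementary;*
- *(II) $\Delta_x[-k]$, where $x=(b,\pi)$, the centralizer of $\nu_b$ is a maximal proper Levi subgroup, and $|\nu_b|\le\|A\|$.*

*Proof.* We may take $Q$ standard and $A=\nabla_y[-k]$. By (F3) and transitivity, we may shrink $M$ so that $y$ lies on a basic stratum. Let $\nu$ be its slope. Only finitely many slopes have norm at most $\|A\|$, and we use descending induction on $\langle\rho,\nu\rangle$.

If $\nu$ is dominant for $G$, then (F3) shows that $\mathrm{Eis}_QA$ is an extension of objects of type (I). Otherwise choose a simple root $\alpha$ with $\langle\alpha,\nu\rangle<0$. Let $M'$ be the standard Levi subgroup generated by $M$ and $\alpha$. If $M'=G$, then $\mathrm{Eis}_QA$ has type (II), by (F3).

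Suppose that $M'\neq G$. By (b), the Eisenstein series of $A$ on $\mathrm{Bun}_{M'}$ is an extension of allowed objects $\nabla_{y'}[-k']$. The slope $\nu'$ of $y'$ satisfies $|\nu'|\le|\nu|$ by Lemma 2.2. It is $M'$-dominant and has the same projection to the centre of $M'$ as $\nu$. Since $\langle\rho_{M'},\nu'\rangle\ge0>\langle\rho_{M'},\nu\rangle$, we get $\langle\rho,\nu'\rangle>\langle\rho,\nu\rangle$. So the induction hypothesis applies to each $y'$. ∎

### 4.2. Extensions between Eisenstein series

Define the double orthogonal
$$\mathcal C^a=\Bigl({}^\perp\{\mathrm{Eis}_QA':\ Q\text{ proper with Levi factor }M',\ A'\in\mathcal D^{\ge a}_{M'}\}\Bigr)^\perp .$$
It is closed under extensions and summands, and $\mathcal C^a[-1]=\mathcal C^{a+1}\subset\mathcal C^a$. Lemma 2.1, property (c) and adjunction give
$$T^s_V\mathcal C^a\subset\mathcal C^{a+s}.\tag{4.1}$$

**Proposition 4.3.** *Let $M\neq G$ and $A\in{}^\perp\mathcal D_M^{\ge a}$. Then every Eisenstein series of $A$ lies in ${}^\perp\mathcal C^a$.*

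*Proof.* After conjugation, the parabolic is $\bar P$ with $P=MU$ standard. Fix $\mathcal F=\mathrm{Eis}_QA'$ as in the definition of $\mathcal C^a$. We must show that $\operatorname{Hom}(\mathrm{Eis}_{\bar P}A,\mathcal F)=0$. We may assume that $A$ lives on one component, and we use descending induction on the integer $H=\langle2\rho_P,\deg A\rangle$.

By (F2), the group in question is $\operatorname{Hom}(\mathbb D\mathcal F,\mathrm{Eis}_P\mathbb DA)$. For a bundle in the support of $\mathrm{Eis}_P\mathbb DA$, the adjoint bundle has a subbundle of degree $H$. So for large $H$ this support misses a finite open set containing the support of $\mathbb D\mathcal F$, and the group vanishes.

For the inductive step, Lemma 2.4 lets us take $A=\Delta_x[-k]$. Let $\nu$ be the slope of $x$. Let $\lambda_0$ be the sum of the coroots of $U$, which is central in $M$ and positive on the roots of $U$. Put $\lambda=n\lambda_0$ for large $n$, and let $V$ be the irreducible representation of $\widehat G$ of highest weight $\lambda$.

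On $\mathrm{Bun}_M$ the operator $T_\lambda$ is a translation. So $T_\lambda A=\Delta_{x'}[-k]$, where $x'$ lies on a stratum $b'$ of slope $\nu'=\nu+\lambda$, and $W_E$ acts with a single slope $t$. By (c) and adjunction, Hecke operators of slope $s$ send ${}^\perp\mathcal D_M^{\ge a}$ into ${}^\perp\mathcal D_M^{\ge a+s}$. In particular, $(x',k)$ is not $(a+t)$-allowed. For large $n$, (F3) identifies $\mathrm{Eis}_{\bar P}T_\lambda A$ with the sheaf $\Delta_{x'}[-k]$ on $\mathrm{Bun}_G$.

Apply Lemma 2.1 to $\bar P$ and $V^\vee$. The last quotient comes from the line of weight $-\lambda$, so we get a triangle
$$K\to T^{-t}_{V^\vee}\Delta_{x'}[-k]\to\mathrm{Eis}_{\bar P}A .$$
Here $K$ is an extension of Eisenstein series of objects of ${}^\perp\mathcal D_M^{\ge a}$ with larger $H$. By induction, $\operatorname{Hom}(K[1],\mathcal F)=0$. It remains to show that
$$\operatorname{Hom}(\Delta_{x'}[-k],T^t_V\mathcal F)=0 .$$

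By Lemmas 2.1, 2.2 and 4.2, the sheaf $T_V^t\mathcal F$ is an extension of $(a+t)$-allowed objects of types (I) and (II). Those of type (II) have slopes $\nu''$ with $|\nu''|\le|\lambda|+\|A'\|$. Objects of type (I) receive no nonzero maps from $\Delta_{x'}[-k]$, by Lemma 2.4.

Consider an object of type (II) with nonzero stalk at $b'$. Then $\nu'\le\nu''$, and $\nu'$ is dominant. Hence
$$|\nu''-\nu'|^2\le|\nu''|^2-|\nu'|^2=O(n),$$
with a constant depending only on $\nu$, $\lambda_0$ and $\|A'\|$. So $\langle\alpha,\nu''\rangle$ grows linearly in $n$ for each root $\alpha$ of $U$, while $\langle2\rho_P,\nu''-\nu'\rangle=O(\sqrt n)$.

For large $n$, the centralizer of $\nu''$ is therefore contained in $M$. Being maximal, it equals $M$. By (F3), our object is $\mathrm{Eis}_{\bar P}$ of an object of $\mathcal D_M^{\ge a+t}$ supported at a basic point, and the inequalities of Proposition 3.3 hold. So its occurrences on $b'$ are $(a+t)$-allowed, and it receives no nonzero map from $\Delta_{x'}[-k]$. ∎

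If $y$ lies on a non-basic stratum, then $\Delta_y$ and $\nabla_y$ are Eisenstein series of one sheaf on a basic stratum of a proper Levi subgroup. Thus $\Delta_y\in\mathcal C^{-\eta(y)}$ whenever $\eta(y)$ is defined. Moreover, Proposition 4.3 gives
$$\operatorname{Hom}(\nabla_y,C)\ne0\text{ for some }C\in\mathcal C^a\quad\Longrightarrow\quad(y,0)\text{ is }a\text{-allowed}.\tag{4.2}$$

### 4.3. Supercuspidal representations occurring in Eisenstein series

**Lemma 4.4.** *Let $x=(b,\pi)$ be a pair.*

1. *If $x$ is not elementary and occurs in $C\in\mathcal C^a$ in degree $k$, then $(x,k)$ is $a$-allowed.*
2. *If $x$ is not elementary and $(x,k)$ is $a$-allowed, then $\nabla_x[-k]\in\mathcal C^a$.*
3. *If $x$ is elementary and occurs in $C\in\mathcal C^a$ in degree $k$, then $\nabla_x[-k]\in\mathcal C^a$.*

*Proof.* (1) We may assume that $k$ is the lowest degree of the summand of $C_b$ with the supercuspidal support of $\pi$, and that $\pi\subset H^k(C_b)$. Then (F4) gives a nonzero map $\mathrm{Eis}_{P'}\nabla_y[-k]\to C$, where $\nabla_y=\Delta_y$. Apply Proposition 4.3.

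For (2) and (3) we use the following observation. Fix $b$, $k$ and a supercuspidal support for $G_b(E)$. Suppose that each irreducible $\pi'$ with this support embeds in $H^k(N)$ for some complex $N$ that lies in degrees $\ge k$, has only this support, and satisfies $i^{\mathrm{ren}}_{b!}N\in\mathcal C^a$. Then $\nabla_{(b,\pi')}[-k]\in\mathcal C^a$ for all these $\pi'$.

Indeed, suppose that $A\in{}^\perp\mathcal C^a$ has a nonzero map to one of them. There are finitely many $\pi'$, and $R\operatorname{Hom}$ between finite sheaves is bounded below. So we can choose $\pi'$ and a maximal $k'\ge k$ with $\operatorname{Hom}(A,\nabla_{(b,\pi')}[-k'])\ne0$. The cone of $\pi'[-k']\to N[k-k']$ lies in degrees $\ge k'$. By maximality, our nonzero group injects into $\operatorname{Hom}(A,i^{\mathrm{ren}}_{b!}N[k-k'])=0$, which is absurd.

Part (2) follows on taking $N=I[-k]$, with $I$ as in (F4).

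For (3), let $C'\to C$ be the extension by zero of the supercuspidal part of the restriction of $C$ to the semistable locus. Its cone lies in $\mathcal C^a$ by (1) and (2). Hence so do $C'$ and its $x$-isotypic summand. Apply the observation to this summand in its lowest degree. ∎

**Proposition 4.5.** *Let $x$ be an elementary pair occurring in an object of some $\mathcal C^a$. There is a unique real number $\eta(x)$ such that*
$$\nabla_x\in\mathcal C^c\iff-\eta(x)\in c+\mathbb N .$$
*The pair $x^*$ satisfies the same hypothesis, and $\eta(x)+\eta(x^*)=d(x)$. The parameter $\varphi_x$ is not supercuspidal.*

*Proof.* The sheaves in which $x$ does not occur form a right orthogonal. So $x$ occurs in one of the Eisenstein series defining $\mathcal C^a$. By Lemma 4.2, it occurs in some $\Delta_y$, where $y=(b,\sigma)$, $b$ is not basic, and $\eta(y)$ is defined. In particular $\varphi_x=\varphi_y$ is not supercuspidal.

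Choose such a $y$ with $b$ minimal. Let $N$ be the extension by zero of the $x$-isotypic summand of $\Delta_y$ on the basic stratum. Let $j\le j'$ be its lowest and highest degrees.

*Step 1: $j'>j$.* Let $\psi:G_b(E)\to\mathbb Z$ be a surjection proportional to $\log\delta_b$. It is trivial on $Z(G)(E)$, but not on the centre of $G_b(E)$. Let $\tilde\sigma=\sigma[u^{\pm1}]$, with $g$ acting by $\sigma(g)u^{\psi(g)}$. This representation is finitely generated, and $\sigma$ is the cone of $u-1$ on it.

By (F1), the stalk of $i^{\mathrm{ren}}_{b\sharp}\tilde\sigma$ on the basic stratum is compact. The group $Z(G)(E)$ acts on every $G$-bundle, so it acts on the cohomology of this stalk by the central character of $\sigma$. The part of the stalk in the supercuspidal block of $x$ therefore has total cohomology of finite length. So the alternating multiplicity of $x$ in the cone of $u-1$ is zero. Thus $N$ is not concentrated in one degree.

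*Step 2: there is a nonzero map $\nabla_y\to\nabla_x[1-j']$.* We first claim that $R\operatorname{Hom}(\nabla_z,\nabla_x)=0$ for every pair $z\ne x$ on a stratum $b'<b$, provided that $z$ is elementary or $\eta(z)$ is defined.

For basic $b'$ this holds because the supercuspidal supports differ. For non-basic $b'$ we have $R\operatorname{Hom}(\Delta_z,\nabla_x)=0$. The fibre of $\Delta_z\to\nabla_z$ lives on smaller strata. The pairs occurring in it satisfy the same conditions, by the minimality of $b$ and Lemma 4.4(1). The claim follows by induction on $b'$.

Let $K$ be the fibre of $\Delta_y\to\nabla_y$. The claim applies to all pairs occurring in the cone of $N\to K$. Hence
$$R\operatorname{Hom}(\nabla_y,\nabla_x)=R\operatorname{Hom}(K[1],\nabla_x)=R\operatorname{Hom}(N[1],\nabla_x).$$
An irreducible quotient of $H^{j'}(N)$ gives the required map.

*Step 3: definition of $\eta(x)$.* Put $\eta(x)=\eta(y)+j$. Lemma 4.4(3), applied to $\Delta_y$, gives $\nabla_x\in\mathcal C^{-\eta(x)}$. Conversely, suppose that $\nabla_x\in\mathcal C^c$. Step 2 and (4.2) give $-\eta(y)\in c+j'-1+\mathbb N$, that is,
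$$-\eta(x)\in c+(j'-j-1)+\mathbb N .$$
By Step 1 this proves the equivalence, which determines $\eta(x)$ uniquely. Taking $c=-\eta(x)$ shows that $j'=j+1$.

*Step 4: duality.* We now have two nonzero maps
$$\nabla_y\to\nabla_x[-j],\qquad\nabla_x[-j]\to\Delta_y.\tag{4.3}$$
Put $j^*=d(x)-d(y)-j$. Applying $\mathbb D$ gives nonzero maps $\nabla_{x^*}[-j^*]\to\Delta_{y^*}$ and $\nabla_{y^*}\to\nabla_{x^*}[-j^*]$.

The first shows that $x^*$ occurs in $\Delta_{y^*}$ in some degree $\le j^*$. So Step 3 applies to $x^*$, and with Lemma 4.4(3) it gives $\eta(x^*)\le\eta(y^*)+j^*$. The second map and (4.2) give the opposite inequality. Since $\eta(y^*)=d(y)-\eta(y)$, we get $\eta(x^*)=d(x)-\eta(x)$. ∎

### 4.4. Supercuspidal parameters

The next argument rules out a loss of degree by iterating it, in the spirit of [Gai04].

**Lemma 4.6.** *There is a real function $\eta$ on the pairs with supercuspidal parameter such that $k-s=\eta(y)-\eta(x)$ whenever $y$ occurs in $T^s_V\nabla_x$ in degree $k$.*

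*Proof.* Call such an occurrence an arrow $x\to y$ of length $k-s$. By (F6), the sheaf $T_V^s\nabla_x$ is a direct sum of isotypic complexes for elementary pairs. We establish three properties.

First, arrows $x\to y\to z$ of lengths $c$ and $c'$ give an arrow $x\to z$ of length at most $c+c'$. Indeed, let $N$ be a $y$-isotypic complex with lowest degree $k$, and let $k'$ be the lowest degree of $z$ in $T^{s'}_{V'}\nabla_y$. On $y$-isotypic representations, the $z$-part of $H^{k'}T_{V'}^{s'}$ is left exact, and the $z$-parts in lower degrees vanish. So $z$ occurs in $T^{s'}_{V'}N$ in degree $k+k'$. Now use (F5).

Second, an arrow $x\to y$ of length $c$ gives an arrow $y\to x$ of length at most $-c$. Indeed, if $k$ is the highest degree of $y$ in $T_V^s\nabla_x$, there is a nonzero map $T^s_V\nabla_x\to\nabla_y[-k]$. Its adjoint shows that $x$ occurs in $T^{-s}_{V^\vee}\nabla_y$ in some degree $\le-k$.

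Third, the lengths of the arrows $x\to x$ are bounded. Only representations $V$ of $\widehat G/Z(\widehat G)$ contribute to them. In the stack of parameters for this group, the image of $\varphi_x$ is a connected component $BS$ with $S$ finite [FS21, X.2]. A power of Frobenius centralizes this parameter, so Frobenius has finite order and $s=0$. The group $S$ has finitely many irreducible representations. By the spectral action, there is therefore a single $V_0$ such that each $T_V\nabla_x$ is a summand of a direct sum of copies of $T_{V_0}\nabla_x$. This bounds $k$.

The first and third properties show that loops have non-negative length. With the second, it follows that all arrows $x\to y$ have the same length $c(x,y)$, and that $c(y,x)=-c(x,y)$. The first property, applied in both directions, then gives $c(x,z)=c(x,y)+c(y,z)$. Choose a base point $x_0$ in each connected class and put $\eta=c(x_0,-)$. ∎

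*Proof of Theorem 4.1.* Consider the functions of Lemma 4.6 simultaneously on all conjugates of our Levi subgroup under the ambient Weyl group $W$. They form a nonempty real affine space. The group $W$ acts on it. By (F5) and (F6), so does the commuting involution $\eta\mapsto(x\mapsto d(x)-\eta(x^*))$. Averaging gives a fixed point, and we use it to define $\eta$ on pairs with supercuspidal parameter.

On the pairs of Proposition 4.5 we use the value given there. It is canonical, and hence $W$-invariant. On other elementary pairs we leave $\eta$ undefined. Then (a) holds.

By Lemma 4.4 and Proposition 4.5, $\mathcal C^a$ is exactly the part of $\mathcal D_G^{\ge a}$ with non-supercuspidal parameters. This gives (b). Property (c) follows from (4.1) on this part, and from Lemma 4.6 on the rest. ∎

## 5. The abelian categories and explicit bounds

### 5.1. Proof of Theorem 1.1

Let $\mathcal D^{\le a}$ consist of the extensions of the $\Delta_x[-k]$ with $k-\eta(x)\in a-\mathbb N$. Put
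$$\mathcal H^a=\mathcal D^{\le a}\cap\mathcal D^{\ge a},\qquad\mathcal D^{(a)}=\bigcup_n\mathcal D^{\ge a-n}.$$

*The t-structure.* By (F1) and Theorem 4.1(a), $\mathbb D$ exchanges $\mathcal D^{\ge a}$ and $\mathcal D^{\le-a}$. By (F3) and Theorem 4.1(b), $\Delta_x\in\mathcal D^{\ge-\eta(x)}$. Dualizing, we see that both $\Delta_x$ and $\nabla_x$ lie in $\mathcal H^{-\eta(x)}$.

So $\mathcal D^{(a)}$ is generated by the $\Delta_x$ with $\eta(x)\in-a+\mathbb Z$, and also by the corresponding $\nabla_x$. These categories are therefore mutually orthogonal for distinct $a\in\mathbb R/\mathbb Z$. The construction in Lemma 2.4 stays inside $\mathcal D^{(a)}$. It shows that $(\mathcal D^{\le a},\mathcal D^{\ge a})$ is a bounded t-structure there.

Let $\Omega$ be a finite open set with a closed point $b$. On sheaves supported in $\Omega$, the functor $A\mapsto A_b$ has fully faithful left and right adjoints $i^{\mathrm{ren}}_{b\sharp}$ and $i^{\mathrm{ren}}_{b!}$. This is a recollement, and our t-structure is the glued one. By [BBD82, §1.4] and induction on $\Omega$, the heart has finite length and its simple objects are the shifts of the $\mathcal L_x$ that lie in it. This proves (2) on the domain of $\eta$.

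*Exactness.* Left exactness of $\mathrm{Eis}_P$ and $T_V^s$ is Theorem 4.1. Right exactness follows from (F2) for $\mathrm{Eis}_P$, and by adjunction for $T^s_V$. This proves (3).

*The domain of $\eta$.* We prove (4) by induction on $G$. It is trivial for a supercuspidal parameter. If $x$ is not elementary, then $\mathcal L_x\subset\nabla_x\subset\mathrm{Eis}_P\nabla_y$ by (F4). In the remaining case, $\mathcal L_x[-j]\subset\Delta_y$ by (4.3). In both cases the larger object is the Eisenstein series of a simple object for a proper Levi subgroup. Exactness and transitivity give (4).

An embedding of $\mathcal L_x$ in an object of the heart gives a nonzero map from $\Delta_x$, so $x$ occurs in that object. Hence every pair in the domain of $\eta$ is accessible. The converse follows from Theorem 4.1(b). Thus $\mathcal D_G^{\mathrm{acc}}=\bigoplus_{0\le a<1}\mathcal D^{(a)}$.

*The derived category.* By [BBD82, 3.1.16], it suffices to show that every map $A\to A'[n]$, with $A,A'\in\mathcal H^a$ and $n\ge1$, is killed by an epimorphism onto $A$. We prove this within the objects supported on $\Omega$, by induction on $\Omega$ and then on $n$. The case $n=1$ is formal. We suppress the shifts that place objects in $\mathcal H^a$.

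The assertion is stable under extensions in $A'$. The sequence $0\to\mathcal L_x\to\nabla_x\to\nabla_x/\mathcal L_x\to0$ and induction on $n$ then reduce us to $A'=\nabla_x$. Let $b$ be closed in $\Omega$.

Suppose that $x=(b,\pi)$. The map is a class in $\operatorname{Ext}^n(A_b,\pi)$. By the Artin–Rees lemma over the Bernstein centre, this group can be computed among representations of finite length. So a surjection $N\to A_b$, with $N$ of finite length, kills the class. Since $i^{\mathrm{ren}}_{b!}$ is exact, the fibre product of $A$ and $i^{\mathrm{ren}}_{b!}N$ over $i^{\mathrm{ren}}_{b!}A_b$ is the required cover.

Suppose that $x$ lies on another stratum. Then the map factors through the cone $C$ of $i^{\mathrm{ren}}_{b\sharp}A_b\to A$. This cone is supported on $\Omega\setminus\{b\}$, and its cohomology for our t-structure lies in degrees $-1$ and $0$. By induction, there is an epimorphism $C'\to H^0(C)$ which lifts to $C$ and kills the map to $\nabla_x[n]$. The homotopy fibre product $A\times_CC'$ is an extension of $i^{\mathrm{ren}}_{b\sharp}A_b$ and $C'$. So it lies in the heart, and it is the required cover. ∎

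### 5.2. Accessible pairs

*Proof of Proposition 1.2.* Both sides of the formula depend only on the cuspidal support, and the formula holds for $T$. By induction, we may assume that $G\ne T$ and that $x=(b,\chi)$ is elementary, with $\chi$ a character of $(G/G_{\mathrm{der}})(E)$.

Let $b'$ be an immediate specialization of $b$. Put $c=\langle2\rho,\nu_{b'}\rangle$ and $y=(b',\chi\delta_{b'}^{-1/2})$. The length of a maximal chain from $b$ to $b'$ in $B(G)$ is
$$\langle\rho,\nu_{b'}-\nu_b\rangle+\tfrac12(\operatorname{rk}_EG_{b'}-\operatorname{rk}_EG_b)$$
by [Cha00, Kot06]. Hence $c+d(y)-d(x)=2$. The pair $y$ is principal and not elementary. By induction it is accessible, and
$$\eta(y)=\langle e(\chi),\nu_b\rangle-\tfrac c2+\tfrac12d(y).$$

The character $\chi$ defines a local system of rank one on the connected open set $\{b,b'\}$. It is indecomposable, so the boundary map $\nabla_y[c]\to\nabla_x[1]$ of its excision triangle is nonzero. Since $\nabla_y\in\mathcal D^{\le-\eta(y)}$, the pair $x$ is accessible and
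$$\eta(x)\ge\eta(y)+c-1=\langle e(\chi),\nu_b\rangle+\tfrac12d(x).$$
The same inequality holds for $\chi^{-1}$. As $\eta(x)+\eta(x^*)=d(x)$, both are equalities. ∎

*Proof of Proposition 1.5.* We treat products of general linear groups by induction. Thus all non-elementary pairs are accessible. The sheaves in which no accessible pair occurs form the right orthogonal of $\mathcal D_G^{\mathrm{acc}}$, so Hecke operators preserve them.

Suppose that $x$ is not accessible. Choose $V\neq0$ such that $T_V\nabla_x$ lives on the component of the trivial bundle. This sheaf is nonzero, because $\nabla_x$ is a summand of $T_{V^\vee}T_V\nabla_x$. A pair occurring in it is inaccessible, hence elementary, hence given by a supercuspidal representation of $G(E)$. Its parameter is supercuspidal by [FS21, IX.7.4]. So it is accessible, a contradiction. ∎

**Remark 5.1.** For general $G$, take a minimal Levi subgroup with an inaccessible pair $x$. Then $x$ is elementary, and no shift of $\nabla_x$ receives a nonzero map from a proper Eisenstein series of a finite sheaf. The right adjoints of Eisenstein series send finite sheaves to sheaves that are finite on each component [HHS24]. So all proper constant terms of $\nabla_x$ vanish.

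Consequently, every pair is accessible as soon as cuspidal sheaves on Levi subgroups have supercuspidal parameters. This is expected in general. See [HM26, §1.2] for the groups that Hansen and Mann call well-understood.

### 5.3. The vanishing theorems

*Proof of Theorem 1.3.* Part (2) says that $T^s_V\nabla_{x_1}\in\mathcal D^{\ge s-\eta(x_1)}$, which is Theorem 4.1(c).

For (1), we may assume that $b_2>b_1$. Write $x_i^\vee=(b_i,\pi_i^\vee)$, which has the cuspidal support of $x_i^*$. By Verdier duality [Han23, §1.1], the smooth dual of $(i^{\mathrm{ren}}_{b_1*}\pi_1)_{b_2}$ is $N=i_{b_2}^{!\mathrm{ren}}\nabla_{x_1^\vee}$. So $\pi_2^\vee$ is a subquotient of $H^{-k}(N)$.

Let $k_0\le-k$ be the lowest degree of the summand of $N$ with this supercuspidal support. An irreducible subrepresentation in that degree gives a nonzero map $\nabla_y\to\nabla_{x_1^\vee}[k_0]$, where $y$ has the cuspidal support of $x_2^\vee$. By (F6), the parameter of $x_1^\vee$ is not supercuspidal. So the target lies in $\mathcal C^{-\eta(x_1^\vee)-k_0}$.

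By (4.2), the pair $x_2^\vee$ is accessible, and $k_0$ lies in $\eta(x_2^\vee)-\eta(x_1^\vee)+\mathbb N$. Hence so does $-k$. Now apply Theorem 4.1(a). ∎

*Proof of Corollary 1.4.* Put $c_i=\langle2\rho,\nu_{b_i}\rangle$. Apply Theorem 1.3(1) to the pairs $(b_i,\pi_i\delta_{b_i}^{-1/2})$ in degree $k-c_2+c_1$. By Proposition 1.2, the value of $\eta-d$ on these pairs is $h(b_i,\pi_i)-c_i$. ∎

### 5.4. Comparison with explicit computations

The computations of [Mil25] are made with torsion coefficients, so we only compare the degrees and characters found there.

**Example 5.2.** Let $b_1$ and $b_2$ correspond to $\mathcal O^2$ and $\mathcal O(-1)\oplus\mathcal O(1)$. By Corollary 1.4, the character $\delta_T^t$ can occur only in degrees $k\le1+2t$. For unramified principal series, Miles finds $t=0,\frac12,1$, with top degrees $1,2,3$ respectively. Each attains the bound, as does the class $\delta_T[-3]$ attached to the trivial representation.

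**Example 5.3.** Let $b_1$ and $b_2$ correspond to $\mathcal O(1/2)$ and $\mathcal O\oplus\mathcal O(1)$, and let $\pi_1$ be trivial. The bound for $\delta_T^t$ is $k\le t$. Miles finds the trivial character in degree $0$ and $\delta_T$ in degree $1$.

**Example 5.4.** For $0\le i\le n-1$, the group $H_c^{n-1+i}$ of Drinfeld's space of dimension $n-1$ is a generalized Steinberg representation twisted by $(-i)$ [SS91]. In Theorem 1.3(2), this is the case where $\pi_1$ is the trivial representation of the units of a division algebra, with $k=i$ and $s=i-\frac{n-1}2$. We have $\eta(x_2)-\eta(x_1)=\frac n2-\frac12$. So the bound is an equality in every degree.

## References

[BBD82] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[Bez03] R. Bezrukavnikov, *Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone*, Represent. Theory 7 (2003).

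[BFGM02] A. Braverman, M. Finkelberg, D. Gaitsgory, I. Mirković, *Intersection cohomology of Drinfeld's compactifications*, Selecta Math. 8 (2002).

[BG02] A. Braverman, D. Gaitsgory, *Geometric Eisenstein series*, Invent. Math. 150 (2002).

[Cha00] C.-L. Chai, *Newton polygons as lattice points*, Amer. J. Math. 122 (2000).

[CW23] S. Cautis, H. Williams, *Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories*, preprint (2023).

[FS21] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[Gai04] D. Gaitsgory, *On a vanishing conjecture appearing in the geometric Langlands correspondence*, Ann. of Math. 160 (2004).

[GHILZ26] I. Gleason, L. Hamann, A. Ivanov, J. Lourenço, K. Zou, *On the schematic and analytic constructions of the local Langlands category*, arXiv:2606.02799.

[Ham22] L. Hamann, *Geometric Eisenstein series, intertwining operators, and Shin's averaging formula*, preprint (2022).

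[Han21] D. Hansen, *On the supercuspidal cohomology of basic local Shimura varieties*, preprint (2021).

[Han23] D. Hansen, *Beijing notes on the categorical local Langlands conjecture*, arXiv:2310.04533.

[HHS24] L. Hamann, D. Hansen, P. Scholze, *Geometric Eisenstein series I: finiteness theorems*, arXiv:2409.07363.

[HI24] L. Hamann, N. Imai, *Dualizing complexes on the moduli of parabolic bundles*, preprint (2024).

[HL23] L. Hamann, S. Y. Lee, *Torsion vanishing for some Shimura varieties*, preprint (2023).

[HM26] D. Hansen, L. Mann, *The categorical local Langlands conjecture*, arXiv:2606.00983.

[Kam10] J. Kamnitzer, *Mirković–Vilonen cycles and polytopes*, Ann. of Math. 171 (2010).

[Kot06] R. Kottwitz, *Dimensions of Newton strata in the adjoint quotient of reductive groups*, Pure Appl. Math. Q. 2 (2006).

[McN11] P. McNamara, *Metaplectic Whittaker functions and crystal bases*, Duke Math. J. 156 (2011).

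[Mil25] J. Miles, *Gluing sheaves along Harder-Narasimhan strata of $\mathrm{Bun}_G$*, arXiv preprint (November 2025).

[Sch25] P. Scholze, *Geometrization of the local Langlands correspondence, motivically*, arXiv:2501.07944.

[SS91] P. Schneider, U. Stuhler, *The cohomology of $p$-adic symmetric spaces*, Invent. Math. 105 (1991).

[Vie24] E. Viehmann, *On Newton strata in the $B_{\mathrm{dR}}^+$-Grassmannian*, Duke Math. J. 173 (2024).

[YZ25] X. Yang, X. Zhu, *On the generic part of the cohomology of Shimura varieties of abelian type*, preprint (2025).
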